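\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\title{A Hilbert Basis Theorem for Tensor Modules of\\ Divergence-Free and Other Lie Algebras of Cartan Type}
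\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Lie algebra of Cartan type acts by derivations on the symmetric algebra $S(V)$ of any module $V$ of tensor fields. This is a polynomial ring in infinitely many variables. In this paper, we prove the ascending chain condition for its invariant ideals, and for the invariant submodules of its finitely generated equivariant modules. The module $V$ may have any finite length, with arbitrary multiplicities. It follows that every two-sided ideal is finitely generated in the enveloping algebra of a Lie algebra built from finitely many tensor modules. Examples are the toroidal extended affine Lie algebras of nullity at least two, the full toroidal Lie algebras and the affine-Virasoro algebras.
\end{abstract}

\section{Introduction}

The natural representations of a Lie algebra of vector fields are its modules of tensor fields. Their algebraic construction is due to Shen \cite{Sh} and Larsson \cite{La}. It applies to the generalized Witt algebras of Kawamoto \cite{Kaw}, the divergence-free algebras of Dokovic and Zhao \cite{DZ} and the Hamiltonian algebras of Osborn and Zhao \cite{OZ}. Mathieu \cite{M} showed that every irreducible Virasoro module with bounded weight multiplicities is a subquotient of a module of tensor fields. Billig and Futorny \cite{BF} proved the same for the vector fields on a torus. Chen \cite{C} classified the indecomposable multiplicity-free modules of the generalized divergence-free algebras with at least three grading derivations, and their composition factors again come from tensor fields. Many larger Lie algebras are assembled from such modules. For instance, a toroidal extended affine Lie algebra (cf.\ \cite{Bi}) is made of the divergence-free vector fields, a central part, and several copies of a multiplicity-free module.

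Less is known about the algebras that these modules generate. Sierra and Walton \cite{SW} proved that the enveloping algebra of the Witt algebra is not noetherian. Petukhov and Sierra \cite[Conjecture 1.3]{PS1} conjectured that, for the positive Witt algebra, the two-sided ideals nevertheless satisfy the ascending chain condition (ACC). Le\'on S\'anchez and Sierra \cite{LS} obtained ACC on the \emph{radical} Poisson ideals of $S(\g)$ for simple graded $\g$ of polynomial growth. Pham \cite{Ph} obtained ACC on two-sided ideals for a family of quotients of the enveloping algebra of the Witt algebra. The full question is recorded as open in \cite{St}. For loop algebras the condition fails \cite{PS2}. On the linear side, Sam, Snowden and Tosteson \cite{SST} proved that finitely generated polynomial representations of polynomial vector fields are noetherian. Feigin, Kanel-Belov and Khoroshkin \cite{FKK} proved that finite tensor products of modules of tensor fields are noetherian over $W_n$, over its subalgebras of finite codimension, and over the Witt algebra.

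In this paper, we prove a general basis theorem which needs no radical hypothesis and treats all degrees at once. Let $\g$ be a Lie algebra of Cartan type on a torus or an affine space, or the Lie algebra of vector fields on a smooth affine variety. Let $V,F_1,\dots,F_t$ be any tensor modules. Then
\[
S(V)\otimes F_1\otimes\cdots\otimes F_t\quad\text{satisfies ACC on $\g$-stable $S(V)$-submodules.}
\]
The precise statement is Theorem \ref{main}. The case $V=0$ is the linear theory. The conjecture of Petukhov and Sierra corresponds to a single irreducible $V$, the adjoint module. The main difficulty lies beyond these two cases. If $V=L\oplus L$ with $L$ irreducible, then the stable ideals already come in continuous families, and proper quotients can have infinite Krull dimension. The ideal of $2\times2$ minors is an example. So one cannot reduce to finitely generated algebras in a single step. We instead remove the composition factors of $V$ one at a time, at the price of enlarging the ring of scalars and shrinking the Lie algebra.

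Several tools are borrowed. The induction along diagonals by the Artin--Rees lemma in Section 3 follows \cite{FKK}. The covers of irreducible modules are a form of the $A$-cover of \cite{BF}. The absorption of traces by determinants in Lemma \ref{hankel} goes back to Razmyslov \cite{Ra} and Zubrilin \cite{Z}. The use of finiteness of $\Tor$, and the idea of Lemma \ref{torsion}, come from Nagpal, Sam and Snowden \cite{NSS}.

The ground field $\F$ is algebraically closed of characteristic $0$. Since ACC descends from field extensions, we may assume that $\F$ is uncountable. Then Schur's lemma holds for irreducible modules of countable dimension. We often use that an $\mathbb N$-filtered module is noetherian if its associated graded module is. Section 2 introduces the algebras and modules and states the main theorems. Section 3 treats $V=0$, Section 4 treats modules with nonzero annihilator, and Section 5 completes the proof.

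\section{The Lie Algebras and Modules}

Let $A\neq\F$ be a finitely generated commutative domain and let $\g$ be a Lie algebra of derivations of $A$. An \emph{$(A,\g)$-module} is a finitely generated $A$-module $F$ with an action of $\g$ such that $u(av)=u(a)v+a(uv)$. Since $\g$ need not be an $A$-module, we fix an $(A,\g)$-module $E$ with a surjective $\g$-homomorphism $E\to\g$. Elements of $E$ act on $\g$-modules through this map.

In a tensor product, $a^{(i)}$ denotes $a$ acting on the $i$th factor, and $I_{ij}$ is the ideal generated by all $a^{(i)}-a^{(j)}$ with $a\in A$. Put $I=I_{12}\subseteq A\otimes A$. We say that $F$ has \emph{order at most $m$} if
\begin{equation}\label{order}
\sum_i a_i\big((b_ie)v\big)=0\qquad\text{for all }\sum_i a_i\otimes b_i\in I^m,\ e\in E,\ v\in F.
\end{equation}
Expanding $\prod_{i=1}^m(1\otimes b_i-b_i\otimes1)$, we then get
\begin{equation}\label{vanish}
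(\mathfrak b^mE)F\subseteq\mathfrak bF\qquad\text{for every ideal }\mathfrak b\text{ of }A.
\end{equation}
This remains true after extending scalars to any commutative algebra. For $(A,\g)$-modules $F,F'$, put
\[
F\boxtimes_pF'=(F\otimes F')/I^p(F\otimes F').
\]
It is an $(A,\g)$-module, with $A$ acting on the first factor.

\begin{lemma}\label{local}
Let $F,F'$ have finite order and let $u\in U(\g)$.

(i) Each $F\boxtimes_pF'$ has finite order.

(ii) For large $p$, the action $E\otimes F\to F$ kills $I^p(E\otimes F)$.

(iii) For large $p$, the map $E\otimes E\to\End F$, $e\otimes e'\mapsto eue'$, kills $I^p(E\otimes E)$.
\end{lemma}

\pf We have $I_{il}\subseteq I_{ij}+I_{jl}$. So a linear map on $A^{\otimes k}$ that kills $I_{ij}^p$ and $I_{jl}^q$ also kills $I_{il}^{p+q}$. For (i), apply this to the map with values $a_1v\otimes a_2(a_3e)v'$, which kills powers of $I_{12}$ and $I_{23}$. For (ii), apply it to $a_1(a_2e)(a_3v)$, which kills powers of $I_{12}$ and $I_{13}$. For (iii), note that $u$ acts by a differential operator. Hence $a_1(a_2e)a_3\,u\,a_4(a_5e')$ kills powers of $I_{12},I_{13},I_{34},I_{45}$, and so a power of $I_{25}$. No exponent depends on $e,e',v,v'$. \epf

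We consider three families. With each we specify a class $\T$ of $(A,\g)$-modules.

\medskip
\noindent{\bf (I)} Let $D\ne0$ be a finite-dimensional space and let $\Gamma$ be a finitely generated subgroup of $D^*$ that spans $D^*$. Let $A=\F[\Gamma]$, with basis $x^\alpha$ and $\partial(x^\alpha)=\alpha(\partial)x^\alpha$ for $\partial\in D$. We allow:
\begin{itemize}
\item the Witt type algebra $\g=\W=A\otimes D$, with $E=\W$;
\item for $\dim D\ge2$, the divergence-free algebra $\g=\mathcal S=\bigoplus_{\alpha\ne0}x^\alpha\ker\alpha$, with $E=\Lambda^2_A\W$ and the map $f\,\partial\wedge\partial'\mapsto\partial'(f)\partial-\partial(f)\partial'$;
\item for a symplectic form on $D^*$, the Hamiltonian algebra $\g=\bigoplus_{\alpha\neq0}\F x^\alpha\partial_\alpha$, where $\beta(\partial_\alpha)=\langle\alpha,\beta\rangle$, with $E=A$ and the map $x^\alpha\mapsto x^\alpha\partial_\alpha$.
\end{itemize}
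The class $\T$ consists of the $(A,\W)$-modules of finite order on which $D$ is diagonalizable. They have finite order for each choice of $E$, since $E\to\W$ is a differential operator. The class contains the Shen--Larsson modules $A\otimes Z$, where $Z$ is a finite-dimensional module of $\mathfrak{gl}(D^*)=D^*\otimes D$, $\mu\in D^*$, and
\begin{equation}\label{shen}
x^\alpha\partial.(x^\beta\otimes z)=x^{\alpha+\beta}\otimes\big((\beta+\mu)(\partial)z+(\alpha\otimes\partial)z\big).
\end{equation}

\noindent{\bf (II)} Let $A=\F[x_1,\dots,x_n]$ and let $\g$ be one of the simple graded algebras $W_n,S_n,H_n,K_n$. Take $E$ to be, respectively, $W_n$, $\Lambda_A^2W_n$, $A$, and the quotient of $W_n$ by the contact distribution. The class $\T$ consists of the $\mathbb Z$-graded $(A,\g)$-modules of finite order.

\medskip
\noindent{\bf (III)} Let $A$ be the coordinate ring of a smooth irreducible affine variety of dimension $n\geq1$, and let $\g=E=\Der A$. The class $\T$ consists of the $(A,\g)$-modules of finite order that are iterated extensions of modules of sections of the natural bundles associated with irreducible rational $GL_n$-modules.

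\medskip
In each family $\g$ is simple and infinite-dimensional (cf.\ \cite{Kaw,DZ,OZ,J}). Since $A\g$ is $\W$ or $\Der A$, the only $\g$-stable ideals of $A$ are $0$ and $A$. The class $\T$ contains $A$ and $E$ and is closed under $\oplus$ and $\boxtimes_p$. In (III) the last fact uses $I^j/I^{j+1}=S^j_A\Omega^1$.

A \emph{tensor module} is a $\g$-module with a finite filtration whose factors are $\g$-subquotients of members of $\T$. The multiplicity-free $\mathcal S$-modules $\mathscr M_\mu$ of \cite{C} are the case $Z=\F$ of (\ref{shen}). The modules $\mathscr A_{\zeta,\eta}$ and $\mathscr B_{\zeta,\eta}$ of \cite{C} have the same composition factors as $\mathscr M_0$, so they are tensor modules too.

Let $N$ be a $\g$-submodule of $F\in\T$, and fix $p$ as in Lemma \ref{local}(ii). We write $\widehat N$ for the image of $E\otimes N$ in $E\boxtimes_pF$. It is an $(A,\g)$-submodule, and the action maps it onto $\g N$.

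\begin{lemma}\label{length}
Every tensor module has finite length.
\end{lemma}

\pf Let $F\in\T$. We first show that a subquotient $N/N'$ of $F$ with trivial action is finite-dimensional.

{\it Case} (I). Let $0\neq\alpha\in\Gamma$ and $x^\alpha\partial\in\g$. Lemma \ref{local}(iii) for $\W$ gives
\[
\sum_{k=0}^p(-1)^k\binom pk(x^{-k\alpha}\partial)(x^{k\alpha}\partial)=0\quad\text{on }F.
\]
Hence $\partial^2N\subseteq N'$. These $\partial$ span $D$ and are diagonalizable. So $N/N'$ is a subquotient of the zero weight space of $F$, which is finite-dimensional.

{\it Case} (II). Passing to top-degree parts, we may assume that $N$ and $N'$ are graded. A basis of the negative part $\g_-$ is an $A$-basis of $\Der A$. So the $\g_-$-invariants of $F$ are the horizontal sections of a connection, and their dimension is at most the rank of $F$. Hence the graded dual of $F$ is finitely generated over the noetherian ring $U(\g_-)$, and the assertion follows.

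{\it Case} (III). We may assume that $F$ comes from an irreducible representation $\rho$ of $GL_n$ (cf.\ \cite{BNZ}). For $f\in A$ and $u\in\g$, the field $fu$ acts as $f\circ u+\rho(df\otimes u)$. Therefore
\[
(f^2u)u-2(fu)(fu)+u(f^2u)=2u(f)\rho(df\otimes u)-2\rho(df\otimes u)^2\quad\text{on }F.
\]
These operators span an $A$-module, since replacing $u$ by $au$ multiplies them by $a^2$. The nonunital algebra $\mathcal B\subseteq\End_AF$ that they generate kills $N/N'$. Its image on each fibre is generated by $\rho(y)^2-\mathrm{tr}(y)\rho(y)$ for $y$ of rank one, so it is $GL_n$-stable.

Suppose this image is nonzero. By irreducibility its radical is zero and its unit is the identity. So at each point some element of $\mathcal B$ has nonzero determinant. These determinants lie in $\mathcal B$ by the Cayley--Hamilton theorem. Thus $1\in\mathcal B$ and $N=N'$.

Otherwise all weights of $\rho$ have entries $0$ and $1$, so $F=\Omega^j$. Using $d$, we reduce to the case in which $N\ne0$ consists of closed $j$-forms with $j\geq1$. The contractions of $N$ with vector fields span a nonzero $(A,\g)$-submodule of $\Omega^{j-1}$. Its images in the fibres are $\mathfrak{gl}_n$-stable, so the quotient has a nonzero stable annihilator and vanishes. Cartan's formula gives $\g N=d\Omega^{j-1}$. The assertion follows because algebraic de Rham cohomology is finite-dimensional.

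Now a nonzero $(A,\g)$-module has positive rank, because its annihilator is stable. So along any monotone chain of submodules $N\subseteq F$, the modules $\widehat N$ are eventually constant. Then $\g N$ is eventually a fixed $N_0$. From that point on the chain lies in the trivial subquotient $\{v\mid\g v\subseteq N_0\}/N_0$, so it stops. \epf

Our induction needs variable scalars. Let $C$ be a finitely generated commutative algebra. Call an ideal $\fa\subseteq C\otimes A$ \emph{cofinite} if the quotient is a finitely generated $C$-module. Products of cofinite ideals are cofinite. Fix $\kappa\geq1$ bounding the order of the module $A$, and put
\[
\h=\h(C,\fa)=\fa^\kappa(C\otimes E).
\]
This space acts $C$-linearly on $C\otimes M$ for each $\g$-module $M$. It preserves $\fa$ by (\ref{vanish}). For $C=\F$ and $\fa=A$, it acts as $\g$ does. Here is our main result.

\begin{theorem}\label{main}
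Let $\g$ belong to one of the families {\rm(I)--(III)}, and let $V,F_1,\dots,F_t$ be tensor modules, $t\ge0$. For every $C$ and every cofinite $\fa$, the module
\[
C\otimes S(V)\otimes F_1\otimes\cdots\otimes F_t
\]
satisfies ACC on the $C\otimes S(V)$-submodules that are stable under $\h(C,\fa)$.
\end{theorem}

\begin{theorem}\label{env}
Let $\mathcal L$ be a Lie algebra with a subalgebra $\mathcal K$. Let $\mathcal K\to\g$ be a homomorphism whose image contains the image of $\h(\F,\fa)$ for some cofinite $\fa$. Suppose that $\mathcal L$ has a finite $\mathcal K$-stable filtration such that $\gr\mathcal L$ is a $\mathcal K$-submodule of a tensor module. Then ACC holds for the Poisson ideals of $S(\mathcal L)$ and for the two-sided ideals of $U(\mathcal L)$.
\end{theorem}

Theorem \ref{env} applies to the following algebras, and hence to their quotients.

(a) Let $\Gamma\simeq\mathbb Z^n$ and $\dim D=n$, and let $\mathfrak s$ be a finite-dimensional Lie algebra with an invariant form. Take
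\[
\mathcal L=(\mathfrak s\otimes A)\oplus(\Omega^1/dA)\oplus\mathcal D,
\]
with the toroidal bracket and any $2$-cocycle of $\mathcal D$ with values in $\Omega^1/dA$. Here $\mathcal D=\g=\W$, or $n\ge2$, $\g=\mathcal S$ and $\mathcal D=\mathcal S+D$. Use $\mathcal K=\Omega^1/dA\oplus\g$ and the filtration by the ideals $\Omega^1/dA$ and $(\mathfrak s\otimes A)\oplus\Omega^1/dA$. This covers the full toroidal, affine-Virasoro and toroidal extended affine Lie algebras.

(b) Let $\F=\mathbb C$. Let $\mathcal L$ be any Lie algebra that contains the Virasoro algebra, or the vector fields on a torus, and is a weight module over it with bounded multiplicities and with weights in finitely many cosets of the root lattice. By \cite{M,BF}, its irreducible subquotients are subquotients of modules (\ref{shen}). Each of them is trivial or has every nonzero element of a coset as a weight. So $\mathcal L$ has finite length, and a composition series serves as the filtration. Examples are the Heisenberg--Virasoro algebra and $W(2,2)$.

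(c) The algebras $\g$ themselves, and their subalgebras of fields vanishing to given orders at finitely many points. The positive Witt algebra is one of these.

\medskip
We make no claim for groups $\Gamma$ that are not finitely generated. The proof of Theorem \ref{main} occupies the next three sections.

\section{The Case $V=0$}

Fix $C$ and $\fa$. In this section a submodule means an $\h$-stable $C$-submodule. We write $U_l$ for the $C$-span of the products of at most $l$ operators from $\h$. A \emph{$t$-point module} is a subquotient of a finite direct sum of modules $C\otimes F_1\otimes\cdots\otimes F_s$ with $s\le t$ and $F_i\in\T$. A \emph{multipoint module} is a $t$-point module for some $t$. To \emph{shrink $\h$} is to replace it by $\h(C,\fa^l)$ for large $l$.

Let $L_b$ be finitely many pairwise nonisomorphic nontrivial irreducible tensor modules, and put $L=\bigoplus_bL_b$. Write $L_b=N/N'$ with $N\subseteq F\in\T$, and put $P_b=\widehat N$. We get a surjective $\g$-homomorphism $\pi:P_b\to L_b$. For $\bb=(b_1,\dots,b_t)$, set
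\[
P_\bb=C\otimes P_{b_1}\otimes\cdots\otimes P_{b_t},\qquad J=\prod_{i<j}I_{ij}\prod_i\fa_i\subseteq C\otimes A^{\otimes t},
\]
where $\fa_i$ is generated by $\fa$ placed in the $i$th factor. Each $J^nP_\bb$ is a submodule. We also write $\pi$ for the map $P_\bb\to C\otimes L^{\otimes t}$.

\begin{lemma}\label{fewer}
For $t\geq1$, the module $P_\bb/J^nP_\bb$ is a $(t-1)$-point module after shrinking $\h$.
\end{lemma}

\pf We have $P_\bb\subseteq F=C\otimes F_1\otimes\cdots\otimes F_t$ with $F_i\in\T$. Apply the Artin--Rees lemma once for each factor $K\in\{I_{ij},\fa_i\}$ of $J$. This gives $q$ such that $P_\bb\cap\bigcap_KK^qF\subseteq J^nP_\bb$. So it is enough to consider the modules $F/K^qF$. For $K=I_{ij}$, two factors merge into $F_i\boxtimes_qF_j\in\T$. For $K=\fa_i$, the $i$th factor becomes $(C\otimes F_i)/\fa^q(C\otimes F_i)$. This is a finitely generated $C$-module, and after shrinking $\h$ acts on it by zero, by (\ref{vanish}). \epf

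The next lemma lets $\h$ act on the tensor factors almost independently. For an operator $X$ on $C\otimes L^{\otimes t}$, put $\langle X\rangle=\sum_{\sigma\in\Sy_t}\sigma X\sigma^{-1}$, where the symmetric group permutes the factors. Elements of $C\otimes E^{\otimes t}$ and $U(\g)^{\otimes t}$ act factor by factor.

\begin{lemma}\label{separate}
For each $u\in U(\g)^{\otimes t}$ there are $n,l$ such that $\langle\omega u\rangle\in U_l$ for all $\omega\in J^n(C\otimes E^{\otimes t})$.
\end{lemma}

\pf First let $u=1$ and $n\geq\kappa$. Then $\omega$ is a sum of tensors $\xi_1\otimes\cdots\otimes\xi_t$ with $\xi_i\in\h$. The corresponding sum of products $\xi_1\cdots\xi_t$ lies in $U_t$. Expanding $\xi_i=\sum_j\xi_i^{(j)}$, we get one term for each map from $\{1,\dots,t\}$ to itself. If the map is not injective, choose consecutive elements $i<j$ of one of its fibres. For large $n$ the term vanishes by Lemma \ref{local}(iii), because $J\subseteq I_{ij}$. The bijections contribute $\langle\omega\rangle$.

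Now suppose that $n,l$ work for $u=u_1\otimes\cdots\otimes u_t$. It suffices to treat $ue^{(j)}$ for $e\in E$. Choose $p\geq\kappa$ as in Lemma \ref{local}(iii) for all the $u_i$. Add a factor with index $0$, and put $K=J^n\fa_0^p\prod_{i\ne j}I_{0i}^p$. Here $J$ and the product still refer to the indices $1,\dots,t$. Then $J^{n+p}\subseteq K+I_{0j}$, so $J^{(n+p)p}\subseteq K+I_{0j}^p$.

Given $c\in J^{(n+p)p}$, choose $\tilde c\in K$ congruent to $c$ modulo $I_{0j}^p$. For $\omega\in C\otimes E^{\otimes t}$, place $e$ in the factor $0$ and write
\[
\tilde c\,(e\otimes\omega)=\sum_s\xi_s\otimes\omega_s,\qquad\xi_s\in\h,\quad\omega_s\in J^n(C\otimes E^{\otimes t}).
\]
Then $U_{l+1}$ contains
\[
\sum_s\langle\omega_su\rangle\xi_s=\sum_{i=1}^t\Big\langle\sum_s\omega_su\,\xi_s^{(i)}\Big\rangle .
\]
By Lemma \ref{local}(iii), the $i$th term depends only on $\tilde c$ modulo $I_{0i}^p$. So it is zero for $i\ne j$, and it equals $\langle c\,\omega\,ue^{(j)}\rangle$ for $i=j$. \epf

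A \emph{form of type $\bb$} is a functional $\ell=\ell_1\otimes\cdots\otimes\ell_t$ with $\ell_i\in L_{b_i}^*\subseteq L^*$.

\begin{lemma}\label{dense}
Let $Z$ be a vector space with trivial action, let $v\in Z\otimes C\otimes L^{\otimes t}$, and let $\ell$ be a form of type $\bb$. There are $n,l$ such that
\begin{equation}\label{sum}
\sum_{\sigma\in\Sy_t}\ell(\sigma^{-1}v)\otimes_C\sigma\pi(y)\in U_lv\qquad\text{for all }y\in J^nP_\bb .
\end{equation}
Here $\ell(\sigma^{-1}v)\in Z\otimes C$.
\end{lemma}

\pf Each $P_b$ is generated over $A$ by the classes of finitely many pure tensors in $E\otimes N$. Hence there are finitely many $z=z_1\otimes\cdots\otimes z_t$, with $z_i\in L_{b_i}$, such that for every $n$ the space $\pi(J^nP_\bb)$ is spanned by the elements $\omega z$ with $\omega\in J^n(C\otimes E^{\otimes t})$.

Fix one such $z$. By the Jacobson density theorem, there is $u_i\in U(\g)$ with $u_iw=\ell_i(w)z_i$ for all the finitely many $w\in L$ occurring in $v$. For $u=u_1\otimes\cdots\otimes u_t$ we get $\langle\omega u\rangle v=\sum_\sigma\ell(\sigma^{-1}v)\otimes\sigma(\omega z)$. Now use Lemma \ref{separate}. \epf

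For $v\in C\otimes L^{\otimes t}$, put $a_\ell(v)=\sum_\sigma\ell(\sigma^{-1}v)\,\sigma\in C[\Sy_t]$. It is a module endomorphism of $C\otimes L^{\otimes t}$.

\begin{lemma}\label{hull}
For any subset $X\subseteq C\otimes L^{\otimes t}$, there are finitely many $v_j\in X$ and forms $\ell^j$ of types $\bb^j$ such that $X$ lies in the image of
\[
\phi:\bigoplus_jP_{\bb^j}\to C\otimes L^{\otimes t},\qquad(y_j)\mapsto\sum_ja_{\ell^j}(v_j)\pi(y_j).
\]
\end{lemma}

\pf For each type $\bb$, the elements $a_\ell(v)$ with $v\in X$ and $\ell$ of type $\bb$ span a finitely generated $C$-module. Choose generators among them. Take bases of the $L_b$. If $w$ runs over the resulting basis of $L^{\otimes t}$ and $\ell_w$ is its coordinate form, then $\sum_wa_{\ell_w}(v)w=t!\,v$. For $v\in X$, every term lies in the image of $\phi$. \epf

\begin{lemma}\label{linear}
Every multipoint module equals $U_lY$ for some $l$ and some finite subset $Y$. In particular, multipoint modules are noetherian, and Theorem \ref{main} holds for $V=0$.
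\end{lemma}

\pf Consider the property that all submodules have the stated form. It passes to subquotients and extensions, and it may be checked after shrinking $\h$. We prove it for $t$-point modules by induction on $t$, for all $\fa$. For $t=0$ it is Hilbert's basis theorem. By Lemma \ref{length}, it is enough to treat $C\otimes L^{\otimes t}$, since a trivial composition factor lowers $t$.

Let $N$ be a submodule, and apply Lemma \ref{hull} to $X=N$. By Lemma \ref{dense}, for large $n,l$,
\[
N_0=\phi\Big(\bigoplus_jJ^nP_{\bb^j}\Big)\subseteq\sum_jU_lv_j\subseteq N\subseteq\operatorname{im}\phi .
\]
By Lemma \ref{fewer}, the induction hypothesis applies to $N/N_0$. Lifts of its generators, together with the $v_j$, give the required set. \epf

\section{The Case of a Nonzero Annihilator}

In Theorem \ref{main} we may replace $V$ by the sum of its composition factors. The trivial ones can be absorbed into $C$ as polynomial variables. So from now on
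\[
V=\bigoplus_bL_b\otimes Q_b,\qquad R=C\otimes S(V),
\]
where the $Q_b$ are finite-dimensional, possibly zero. We grade $R$ by $\deg V=1$ and $\deg C=0$. It is enough to check ACC on graded submodules. We use induction on $\sum_b\dim Q_b$, and assume:

\medskip
\noindent{\bf (H1)} Theorem \ref{main} holds when $\sum_b\dim Q_b$ is smaller, for all $C,\fa$ and $F_i$.
\medskip

An \emph{equivariant module} is a graded $R$-module $M=\bigoplus_{k\geq0}M_k$ in which each $M_k$ is a multipoint module and $\h$ satisfies the Leibniz rule. Submodules and ideals are understood to be graded and $\h$-stable. \emph{Finitely generated} refers to the joint action of $R$ and $\h$. By Lemma \ref{linear}, $M$ is finitely generated if and only if it is generated over $R$ in finitely many degrees. In that case it is a quotient of $S(V)\otimes X$ for a multipoint module $X$.

Following \cite{NSS}, call a graded $S(V)$-module $M$ \emph{FT} if each $\Tor_j(M)=\Tor_j^{S(V)}(M,\F)$ lives in finitely many degrees. If two terms of a short exact sequence are FT, then so is the third. An equivariant module that is FT is finitely generated.

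Call an ideal $\ii\subseteq R$ \emph{good} if every finitely generated equivariant module killed by $\ii$ is noetherian. An ideal containing a good ideal is good.

\begin{lemma}\label{good}
(i) An ideal $\ii$ is good if and only if every finitely generated equivariant module killed by $\ii$ is FT.

(ii) A product of two good ideals is good.

(iii) If $\ii$ is good and $u$ is a finite set of variables of degree $0$, then $\ii[u]\subseteq R[u]$ is good for the pair $(C[u],\fa[u])$.
\end{lemma}

\pf Let $M$ be a finitely generated equivariant module killed by the ideal in question.

(i) By the Koszul complex, $\Tor_j(M)$ is a subquotient of $M\otimes\Lambda^jV$. If $\ii$ is good, it is therefore noetherian. It is killed by $V$, so it lives in finitely many degrees. Conversely, if $M$ and $M/N$ are FT, then $N$ is FT and hence finitely generated.

(ii) Let the product be $\ii\jj$. Since $M/\jj M$ is FT, the exact sequence for $\Tor$ shows that $\jj M$ is finitely generated. It is killed by $\ii$, so both pieces are noetherian.

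(iii) Lifts of the generators of $M$ have bounded degree in $u$. So over $R$ and $\h(C,\fa)$ the generators span a finitely generated equivariant module $M^0$, which is noetherian. By Hilbert's argument $M^0[u]$ is noetherian, and $M$ is its quotient. \epf

\begin{lemma}\label{descent}
Let $\ii\subseteq\jj$ be ideals with $\jj$ good. Suppose that every finitely generated equivariant module $M$ killed by $\ii$ has a graded $R$-linear and $\h$-linear map $M\to M'$ with the following properties: $M'$ is FT, the cokernel is FT, and each element of the kernel is killed by a power of $\jj$. Then $\ii$ is good.
\end{lemma}

\pf The image is FT, so the kernel is finitely generated. Since $\jj$ is stable, a single power of $\jj$ kills the kernel. By Lemma \ref{good} the kernel is FT, and therefore so is $M$. \epf

We will use the following fact twice. It holds because the ideal of minors of a given size in a generic matrix is prime.

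\medskip
\noindent{\bf (D)} Modulo the $(r+1)$-minors of a matrix, the matrix formed by its $r$-minors has vanishing $2\times2$ minors.
\medskip

Suppose $V=V'\oplus L_b$, and write $P=P_b$. For $r\geq1$, let $\fd_r\subseteq R$ be the ideal generated by the Hankel determinants
\[
\det\big(\pi(f_ip_j)\big)_{1\le i,j\le r},\qquad f_i\in A,\ p_j\in P,
\]
whose entries lie in the summand $L_b$. It is a stable ideal.

\begin{lemma}\label{hankel}
Every $\fd_r$ is good.
\end{lemma}

\pf Since $R/\fd_1=C\otimes S(V')$, the case $r=1$ follows from (H1). Assume that $\fd_r$ is good. We apply Lemma \ref{descent} to $\fd_{r+1}\subseteq\fd_r$.

\medskip
{\it Step 1. Two identities.} Let $T=(A^{\otimes r})^{\Sy_r}$, a finitely generated algebra. For $\lambda=f\otimes p\in A^{\otimes r}\otimes P^{\otimes r}$, let $\delta(\lambda)=\delta(f,p)$ be the corresponding determinant. It is the image in $S^r(L_b)$ of $(\mathrm{Alt}f)p$, where $\mathrm{Alt}=\sum_\sigma\mathrm{sgn}(\sigma)\sigma$. So for $\tau\in T$ we have $\delta(\tau f,p)=\delta(f,\tau p)$, which we denote by $\delta(\tau\lambda)$. Modulo $\fd_{r+1}$, fact (D) gives
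\[
\delta(f,\tau p)\delta(f',p')\equiv\delta(f,p')\delta(\tau f',p)\equiv\delta(f,p)\delta(\tau f',p').
\]
That is,
\begin{equation}\label{absorb}
\delta(\tau\lambda)\delta(\mu)\equiv\delta(\lambda)\delta(\tau\mu)\pmod{\fd_{r+1}}.
\end{equation}

Let $\fc\subseteq A\otimes T$ be generated by the elements $c_a=\prod_{j=1}^r(a^{(0)}-a^{(j)})$, $a\in A$. It is $\g$-stable by polarization, and $(A\otimes T)/\fc$ is a finitely generated $T$-module. We claim that
\begin{equation}\label{CH}
\sum_i\pi(p_i)\delta(\tau_i\lambda)\in\fd_{r+1}\qquad\text{for }\sum_ip_i\otimes\tau_i\in\fc(P\otimes T).
\end{equation}
Put $g=1\otimes\mathrm{Alt}f$, and let $z$ be an indeterminate. Antisymmetrize $g\prod_{j\geq1}(z-a^{(j)})$ over all $r+1$ factors, and then set $z=a^{(0)}$. Only the permutations fixing $0$ contribute, so the result is $r!\,c_ag$. Thus $c_ag$ lies in the ideal of $A^{\otimes(r+1)}$ generated by the alternating tensors. Hence $c_agP^{\otimes(r+1)}$ maps into $\fd_{r+1}$, which proves (\ref{CH}).

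\medskip
{\it Step 2. The module $M'$.} Let $M$ be finitely generated and killed by $\fd_{r+1}$. Let $M'$ be the quotient of $T\otimes M$ by the action of the following two stable families in $T\otimes R$:
\[
\tau\otimes\delta(\mu)-1\otimes\delta(\tau\mu),\qquad\qquad\sum_i\tau_i\otimes\pi(p_i)\quad\text{with }\sum_ip_i\otimes\tau_i\in\fc(P\otimes T).
\]
The cokernel of $M\to M'$, $v\mapsto1\otimes v$, is killed by $\fd_r$. It is a finitely generated equivariant module because $T\subseteq A^{\otimes r}$. So it is FT. By (\ref{absorb}) and (\ref{CH}), each map $\tau\otimes v\mapsto\delta(\tau\lambda)v$ from $T\otimes M$ to $M$ factors through $M'$. Hence $\fd_r$ also kills the kernel.

\medskip
{\it Step 3. $M'$ is FT.} Let $B$ be the quotient of $T\otimes S(L_b)$ by the second family. It is a finitely generated algebra, since $(P\otimes T)/\fc(P\otimes T)$ is a finitely generated $T$-module. Put $C'=C\otimes B$. For each $j$, the module $M'\otimes\Lambda^jV$ is a quotient of $G=B\otimes S(V')\otimes X$ for a multipoint module $X$.

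Let $m$ bound the orders of $A$ and $P$, and take $\sum_ie_i\otimes\tau_i\in\fc^m(\h\otimes T)$. The derivation $\sum_i\tau_ie_i$ of $C'$ is zero. Indeed, it kills $T$ by (\ref{order}), since $\fc\subseteq I_{0k}$ for each $k$. It kills $\pi(P)$ by (\ref{vanish}). So this operator acts on $G$ linearly over $C'$, through $S(V')\otimes X$ alone.

Consequently, a subspace of $G$ stable under $C'\otimes S(V')$ and $\h$ is also stable under $\h(C',\fa')$, where $\fa'$ is the cofinite ideal generated by $\fa\fc^m$. By (H1), such subspaces satisfy ACC. The same then holds in the subquotient $\Tor_j(M')$. There $V$ acts by zero, while $C$, $T$ and $\h$ preserve degrees. So $\Tor_j(M')$ lives in finitely many degrees. \epf

Lemmas \ref{good}--\ref{hankel} hold for every $C$. To prove Theorem \ref{main} for our $V$, we now use noetherian induction on $C$, and assume:

\medskip
\noindent{\bf (H2)} Theorem \ref{main} holds for $V$ over every proper quotient of $C$.
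\medskip

If $C$ is not a domain, it has a finite filtration by ideals whose factors are proper quotients of $C$, and we are done. So let $C$ be a domain, and let $\K$ be the fraction field of $R$.

For $q\in Q_b$ and $p\in P_b$, put $\chi_q(p)=\pi(p)\otimes q\in V\subseteq\K$. Together these maps give a $\K$-linear map $\chi:\K\otimes P_b\to\K\otimes Q_b^*$. We write $\chi^{(i)}$ for $\chi$ applied to the $i$th factor of $\K\otimes_CP_\bb$.

\begin{lemma}\label{lift}
Let $y\in\K\otimes_CJ^nP_\bb$ and $q^*\in Q_b^*$. Add a factor $P_b$ with index $0$. There is $\tilde y\in\K\otimes_CJ^nP_{(b,\bb)}$ such that $\chi^{(0)}\tilde y=q^*\otimes y$, and $\chi^{(i)}\tilde y=0$ for every $i\geq1$ with $\chi^{(i)}y=0$.
\end{lemma}

\pf Write $A_\K=\K\otimes A$, which is a domain.

\medskip
{\it Claim. Let $q$ run over a basis of $Q_b$, and let $a_q\in A_\K$. If $\sum_q\chi_q(a_qp)=0$ for all $p\in P_b$, then all $a_q$ are zero.}
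\medskip

The coefficients of the $a_q$ involve finitely many variables of the polynomial ring $R$. Comparing the coefficients of the remaining variables, we see that each $\pi(a_qP_b)$ spans a finite-dimensional subspace of $\K\otimes L_b$. The elements $a\in A_\K$ with this property form an ideal. It is $\g$-stable, since $\pi(u(a)p)=u\pi(ap)-\pi(a(up))$. It is proper, since $L_b$ is infinite-dimensional by the simplicity of $\g$. Now $A$ is irreducible under $A$ and $\g$, with only scalar endomorphisms, so $A_\K$ is irreducible too. Hence the ideal is zero, and the claim follows.

\medskip
Write $y\in Y_1\otimes_\K\cdots\otimes_\K Y_t$ with finite-dimensional $Y_i\subseteq\K\otimes P_{b_i}$. We can take $\chi(Y_i)=0$ whenever $\chi^{(i)}y=0$; call these indices special. Put $N=nt$. We choose $f_1,\dots,f_N\in A_\K$ so that the products $f_S=\prod_{l\in S}f_l$, for $S\subseteq\{1,\dots,N\}$, are linearly independent and satisfy $\chi(f_SY_i)=0$ for all special $i$.

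This can be done one $f_l$ at a time. The vanishing conditions confine $f_l$ to a subspace of finite codimension. If $Z$ is the span of the earlier products, independence requires that $f_lz\ne z'$ for all $z,z'\in Z$ with $z\neq0$. A pair $(z,z')$ excludes at most one element, even over $\overline\K$. So in any finite-dimensional subspace, the excluded elements lie in a variety of dimension at most $2\dim Z$. Thus a choice exists.

Take $0\ne a\in\fa^nA_\K$. By the claim, the functionals $p\mapsto\chi_q(af_Sp)$ are linearly independent. So there is $p\in a(\K\otimes P_b)$ such that $\chi(f_Sp)$ is $q^*$ for $S=\{1,\dots,N\}$ and $0$ for all other $S$. Let $i_1,\dots,i_N$ list each of $1,\dots,t$ exactly $n$ times. Then
\[
\tilde y=\prod_{l=1}^N\big(f_l^{(0)}-f_l^{(i_l)}\big)(p\otimes y)
\]
has the required properties. \epf

\begin{lemma}\label{nonzero}
Every nonzero ideal $\fp\subseteq R$ is good.
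\end{lemma}

\pf We use induction on the least degree $k$ of a nonzero element of $\fp$.

Suppose $0\ne c\in\fp\cap C$. Let $X_1/X_2$ be a multipoint module killed by $c$, where $X_2\subseteq X_1\subseteq F$ and $F$ is a finite sum of modules $C\otimes F_1\otimes\cdots\otimes F_s$. By Lemma \ref{linear}, the chain $\{v\in F\mid c^jv\in X_2\}$ stabilizes. Hence $X_1\cap c^jF\subseteq X_2$ for large $j$. So $X_1/X_2$ is a subquotient of $F/c^jF$, and (H2) shows that $\fp$ is good. Now let $k\geq1$.

\medskip
{\it Step 1. A linear relation.} For $\theta\in C\otimes Q_{b_1}\otimes\cdots\otimes Q_{b_k}$ and $y\in P_{(b_1,\dots,b_k)}$, let $\theta(y)\in R$ be the image of $\theta\otimes\pi(y)\in C\otimes V^{\otimes k}$. Lift a nonzero element of degree $k$ in $\fp$ to a symmetric tensor
\[
v\in C\otimes V^{\otimes k}\subseteq Q^{\otimes k}\otimes C\otimes L^{\otimes k},\qquad Q=\bigoplus_bQ_b.
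\]
Choose a form $\ell$ with $\theta=\ell(v)\neq0$, and write its type as $(b,\bb)$. By the symmetry of $v$, the sum in (\ref{sum}) maps to $k!\,\theta(y)$. Hence $\theta(J^nP_{(b,\bb)})\subseteq\fp$ for some $n$.

Let $q_1,\dots,q_s$ be a basis of $Q_b$, and write $\theta=\sum_jq_j\otimes\theta_j$. Put
\[
P=P_b,\quad Y=J^nP_\bb,\quad T=C\otimes A^{\otimes(k-1)},\quad\fc=\fa_0^n\prod_{i=1}^{k-1}I_{0i}^n\subseteq A\otimes T.
\]
We have obtained:
\begin{equation}\label{relation}
\text{the map }p\otimes y\mapsto\sum_j\chi_{q_j}(p)\theta_j(y)\text{ sends }\fc(P\otimes Y)\text{ into }\fp.
\end{equation}
By repeated use of Lemma \ref{lift}, applying $\chi$ to all factors maps $\K\otimes_CY$ onto its whole target. So $\theta_j(Y)\ne0$ whenever $\theta_j\neq0$. By induction on $k$, the ideal generated by $\fp$ and all the $\theta_j(Y)$ is good.

\medskip
{\it Step 2. Reduction to one family of minors.} For a nonempty $S\subseteq\{1,\dots,s\}$, let $\mathfrak m_S$ be the stable ideal generated by the minors $\det(\theta_j(y_i))$, where $j\in S$, $1\le i\le|S|$ and $y_i\in Y$. Add these ideals to $\fp$ one at a time, in order of decreasing $|S|$. The last ideal obtained is good. So it suffices to prove the following. If $\ii\supseteq\fp$ contains all these minors of size $e+1$, and $\jj=\ii+\mathfrak m_S$ is good for some $S$ of size $e$, then $\ii$ is good.

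We may take $S=\{1,\dots,e\}$. Let $Y'$ and $T'$ be the $e$th tensor powers of $Y$ and $T$ over $C$. Let $\fc'\subseteq A\otimes T'$ be the product of the $e$ copies of $\fc$. Let $\Delta_j:Y'\to R$ be the minor with columns $\theta_j,\theta_2,\dots,\theta_e$, so that $\Delta_1(Y')$ generates $\mathfrak m_S$. By (D),
\begin{equation}\label{rankone}
\Delta_i(y)\Delta_j(y')\equiv\Delta_j(y)\Delta_i(y')\pmod\ii.
\end{equation}
Expanding along the first column, we see that (\ref{relation}) holds with $\Delta_j,\fc',Y'$ in place of $\theta_j,\fc,Y$.

\medskip
{\it Step 3. Adjoining the ratios $\Delta_j/\Delta_1$.} Let $u=(u_2,\dots,u_s)$ be variables of degree $0$, and put $u_1=1$. Let $\ii'\subseteq R[u]$ be generated by $\ii$ and all $u_j\Delta_1(y)-\Delta_j(y)$. We show that $\ii'$ is good.

Put $\chi_u=\sum_ju_j\chi_{q_j}$. Let $\fd'_r$ be generated by the $r\times r$ determinants $\det(\chi_u(f_ip_l))$. After the change of basis $q_1\mapsto\sum_ju_jq_j$, Lemma \ref{hankel} over $C[u]$ shows that $\fd_r'$ is good. For fixed $p_1,\dots,p_r$, consider the map
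\[
A^{\otimes r}\otimes Y'\to R[u]/\ii',\qquad f_1\otimes\cdots\otimes f_r\otimes y\mapsto\det\big(\chi_u(f_ip_l)\big)\Delta_1(y).
\]
It is alternating in the $f_i$. Modulo $\ii'$ we have $\chi_u(p)\Delta_1(y)\equiv\sum_j\chi_{q_j}(p)\Delta_j(y)$, so the map kills $\fc'$ placed in any one of the $r$ factors. Hence it factors through
\[
\Lambda^r_{T'}\big((A\otimes T')/\fc'\big)\otimes_{T'}Y'.
\]
This is zero for large $r$, because $(A\otimes T')/\fc'$ is a finitely generated $T'$-module. Thus $\fd'_r\cdot\jj[u]\subseteq\ii'$, and $\ii'$ is good by Lemma \ref{good}.

\medskip
{\it Step 4. Descent.} Let $M$ be a finitely generated equivariant module killed by $\ii$. Put $M'=M[u]/\ii'M[u]$. It is FT by Step 3.

Let $M'_{(d)}$ be the image of $M[u]_{\le d}$, the polynomials of degree at most $d$ in $u$. Then $\bigoplus_{d\geq1}M'_{(d)}/M'_{(d-1)}$ is a finitely generated equivariant module over $R[u]$. It is killed by $\jj$, since $u_j\Delta_1=\Delta_j$ on $M'$. So it is FT by Lemma \ref{good}(iii). In other words, the degrees in $\Tor_i(M'_{(d)}/M'_{(d-1)})$ are bounded independently of $d$. Since $\Tor$ commutes with direct limits, the cokernel $M'/M'_{(0)}$ of $M\to M'$ is FT.

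Finally, for $y_1,\dots,y_d\in Y'$, define
\[
M[u]_{\le d}\to M,\qquad u_{j_1}\cdots u_{j_d}v\mapsto\Delta_{j_1}(y_1)\cdots\Delta_{j_d}(y_d)v\qquad(1\le j_i\le s).
\]
By (\ref{rankone}), this map is well defined and kills $(u_j\Delta_1(y)-\Delta_j(y))M[u]_{\le d-1}$. So each element of the kernel of $M\to M'$ is killed by some $\jj^d$. Lemma \ref{descent} now shows that $\ii$ is good. \epf

\section{The General Case}

We keep the hypotheses (H1) and (H2), with $C$ a domain. Lemma \ref{nonzero} is then available for every cofinite $\fa$.

\begin{lemma}\label{torsion}
A finitely generated equivariant module $M$ with $\K\otimes_RM=0$ is FT.
\end{lemma}

\pf By Lemma \ref{linear}, $M=R\,U_lY$ for some $l$ and some finite set $Y$. Choose $0\neq r\in R$ with $rY=0$. If $r^iv=0$ and $e\in\h$, then
\[
r^{i+1}ev=e(r^{i+1}v)-(i+1)e(r)r^iv=0.
\]
Hence $r^{l+1}M=0$. So the annihilator of $M$ is a nonzero graded stable ideal, and Lemma \ref{nonzero} applies. \epf

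\begin{lemma}\label{generic}
If $X$ is a $t$-point module, then every submodule of $S(V)\otimes X$ is FT.
\end{lemma}

\pf The property that all submodules are FT passes to subquotients and extensions, and it may be checked after shrinking $\h$. We use induction on $t$, for all $\fa$. For $t=0$ it is enough to take $X=C$, and the assertion follows from Lemma \ref{nonzero}. For $t\geq1$ we may take $X=C\otimes L^{\otimes t}$, after adding to $L$ further summands $L_b$ with $Q_b=0$. Let $N\subseteq R\otimes L^{\otimes t}$ be a submodule.

\medskip
{\it Step 1. A free module containing $N$.} Lift $\xi\in N_m$ to a tensor $v\in C\otimes V^{\otimes m}\otimes L^{\otimes t}$ that is symmetric in the factors $V$. A \emph{coefficient} of $\xi$ is an element $v'\in C\otimes L^{\otimes t}$ obtained by applying functionals $\ell_i\otimes q_i^*\in L_{c_i}^*\otimes Q_{c_i}^*$, $1\le i\le m$, to these factors. Apply Lemma \ref{hull} to the set of all coefficients of homogeneous elements of $N$. Extend the resulting map $\phi$ to
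\[
\Phi:G=S(V)\otimes\bigoplus_jP_{\bb^j}\to R\otimes L^{\otimes t}.
\]
Then $N\subseteq\operatorname{im}\Phi$. Both $G$ and $\ker\Phi=S(V)\otimes\ker\phi$ are FT.

\medskip
{\it Step 2. Elements of $\K N$.} Let $v'$ be a coefficient of $\xi$ as above, and let $\ell$ be a form of type $\bb$. We claim that, for large $n$,
\begin{equation}\label{key}
a_\ell(v')\pi(y)\in\K N\quad\text{for all }y\in\K\otimes_CJ^nP_\bb\text{ with }\chi^{(1)}y=\cdots=\chi^{(t)}y=0.
\end{equation}
Regard $v$ as an element of $Q^{\otimes m}\otimes C\otimes L^{\otimes(m+t)}$. Choose $n$ by Lemma \ref{dense} for $v$ and the form $\ell_1\otimes\cdots\otimes\ell_m\otimes\ell$. Applying Lemma \ref{lift} $m$ times, we get
\[
\tilde y\in\K\otimes_CJ^nP_{(c_1,\dots,c_m,\bb)}
\]
with two properties. It is killed by $\chi$ in each of its last $t$ factors. Applying $\chi$ to all of its first $m$ factors gives $q_1^*\otimes\cdots\otimes q_m^*\otimes y$.

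Insert $\tilde y$ into the $\K$-linear extension of (\ref{sum}), and map the result to $\K\otimes L^{\otimes t}$. The image lies in $\K N$. This map applies $\chi$ to the first $m$ factors and pairs the outcome with $Q^{\otimes m}$. So the terms with $\sigma\notin\Sy_m\times\Sy_t$ vanish. By the symmetry of $v$, the remaining terms add up to $m!\,a_\ell(v')\pi(y)$. This proves (\ref{key}).

\medskip
{\it Step 3. Conclusion.} Choose one $n$ for which (\ref{key}) holds for all the pairs $(v_j,\ell^j)$ defining $\phi$. Let $K\subseteq G$ consist of the elements of $S(V)\otimes\bigoplus_jJ^nP_{\bb^j}$ whose components are killed by all the $\chi^{(i)}$. Up to a shift of degree, each $\chi^{(i)}$ is a homomorphism to a module $S(V)\otimes X'$ with $X'$ a $(t-1)$-point module. So by Lemma \ref{fewer} and induction, every submodule of $G/K$ is FT. In particular $K$ is FT, and hence finitely generated.

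Put $N'=\Phi^{-1}(N)$. By (\ref{key}), the module $K/(K\cap N')$ is $R$-torsion. So it is FT by Lemma \ref{torsion}. Therefore $K\cap N'$ is FT. Since $N'/(K\cap N')$ is a submodule of $G/K$, the module $N'$ is FT. Finally, $N=N'/\ker\Phi$ is FT. \epf

\noindent{\bf Proof of Theorem \ref{main}.} By Lemma \ref{generic}, every graded submodule of $S(V)\otimes X$ is finitely generated when $X$ is a multipoint module. The module $C\otimes F_1\otimes\cdots\otimes F_t$ is an iterated extension of such $X$. This completes the induction on $C$, and with it the induction on $\sum_b\dim Q_b$. \epf

\noindent{\bf Proof of Theorem \ref{env}.} Let $\gr\mathcal L\subseteq V$ with $V$ a tensor module. A $\mathcal K$-stable ideal $\fp$ of $S(\gr\mathcal L)$ generates a $\mathcal K$-stable ideal of $S(V)$. Its intersection with $S(\gr\mathcal L)$ is $\fp$, because $S(V)$ is a polynomial ring over $S(\gr\mathcal L)$. So by Theorem \ref{main}, the $\mathcal K$-stable ideals of $S(\gr\mathcal L)$ satisfy ACC.

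The filtration of $\mathcal L$ induces an $\mathbb N$-filtration of $S(\mathcal L)$ with associated graded algebra $S(\gr\mathcal L)$. Hence ACC holds for the $\mathcal K$-stable ideals of $S(\mathcal L)$, which include the Poisson ideals. The Poincar\'e--Birkhoff--Witt filtration takes two-sided ideals of $U(\mathcal L)$ to Poisson ideals of $S(\mathcal L)$ and preserves strict inclusions. So the two-sided ideals satisfy ACC as well. \epf

\end{document}
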